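\documentclass{article}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NP}{\cc{NP}}
\newcommand{\MA}{\cc{MA}}
\newcommand{\prMA}{\cc{prMA}}
\newcommand{\coRP}{\cc{coRP}}
\newcommand{\EcoRP}{\exists{\cdot}\cc{coRP}}
\newcommand{\Avoid}{\cc{Avoid}}
\newcommand{\ioSIZE}{\textit{i.o.-}\cc{SIZE}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\Ext}{\cc{Ext}}
\newcommand{\Enc}{\cc{Enc}}
\newcommand{\Dec}{\cc{Dec}}
\newcommand{\Syn}{\cc{Syn}}
\newcommand{\Chk}{\cc{Check}}
\newcommand{\Eq}{\cc{Eq}}
\DeclareMathOperator{\poly}{poly}
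\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}

\title{Exponential Time with a Merlin--Arthur Oracle Requires\\ Near-Maximum Circuit Size: No Promise, No Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Li \cite{Li24} gave a single-valued $\cc{FS_2P}$ algorithm for the Range Avoidance problem ($\Avoid$) and deduced that $\cc{S_2E}\not\subset\ioSIZE[2^n/n]$. Ren and Williams \cite{RW26} recently obtained a near-maximum lower bound for exponential time with a \emph{promise}-$\MA$ oracle, using one bit of advice and on infinitely many input lengths.

We solve every instance of $\Avoid$ in deterministic polynomial time with an oracle for one \emph{language} in $\MA$. This has the following consequences.
\begin{enumerate}
    \item $\cc{E}^{\MA}\not\subset\ioSIZE[2^n/n]$.
    \item $\cc{P}^{\MA}=\cc{P}^{\prMA}$, and $\MA$ has a Turing-complete language.
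    \item $\cc{E}^{\NP}\not\subset\ioSIZE[2^n/n]$ if and only if $\MA\subseteq\cc{P}^{\NP}$. In particular, $\cc{P}=\cc{RP}$ implies this lower bound.
\end{enumerate}
The main tool is a multiplication code whose codewords can be computed locally from the message and a hint much shorter than the message.
\end{abstract}

\section{Introduction}

Most Boolean functions on $n$ bits need circuits of size about $2^n/n$ \cite{Sha49,FM05}. How small a uniform class contains such a function? For a long time the answer stood at $\cc{E}^{\cc{\Sigma_2P}}$ \cite{Kan82,MVW99}. Chen, Hirahara and Ren \cite{CHR24} lowered it to $\cc{S_2E}/_1$. Li \cite{Li24} then removed the advice bit and obtained hardness on all large input lengths:
\[ \cc{S_2E}\not\subset\ioSIZE[2^n/n]\;. \]

Later progress can be placed along the following chain of inclusions \cite{RS98,Cai07,KP24,HV25}:
\[ \cc{P}^{\NP}\subseteq\cc{P}^{\MA}\subseteq\cc{P}^{\prMA}\subseteq\cc{L_2P}\subseteq\cc{S_2P}\subseteq\cc{ZPP}^{\NP}\;. \]
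Korten and Pitassi \cite{KP24} proved Li's bound for $\cc{L_2E}$, the exponential-time class defined by the linear ordering principle. Ren and Williams \cite{RW26} proved an $\Omega(2^n/n)$ lower bound for $\cc{E}^{\prMA}/_1$ on infinitely many lengths. Outside this chain, Chen, Li and Liang \cite{CLL25} proved an infinitely-often bound for $\cc{AMEXP}$ with $2^{n^\varepsilon}$ bits of advice. This paper reaches $\cc{E}^{\MA}$, with no advice and on all large lengths.

\paragraph{The Range Avoidance Problem}
An instance of $\Avoid$ is a circuit with more outputs than inputs, and a solution is a string that the circuit never outputs \cite{KKMP21,Kor21}. If the circuit maps descriptions of small circuits to their truth tables, the solutions are hard truth tables. An algorithm that always returns the same solution therefore defines a hard language. A deterministic algorithm with a fixed language as its oracle has this property automatically.

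\paragraph{Languages and Promise Problems}
A protocol for a language in $\MA$ must have a gap in its acceptance probability on \emph{every} input. A protocol for a promise problem needs a gap only on the inputs we care about. The difference matters for circuit lower bounds. In a typical argument Merlin sends a small circuit that encodes a long probabilistically checkable proof (PCP). If the best small circuit encodes a slightly damaged proof, Arthur accepts with some intermediate probability, and the protocol defines no language. Most of our work goes into excluding this case.

\subsection{Our Results}

\subsubsection{An algorithm for range avoidance}

We write $\EcoRP$ for the class of languages whose polynomial-length witnesses are recognized in $\coRP$. It is contained in both $\MA$ and $\NP^{\cc{RP}}$.

\begin{theorem}\label{thm:main}
There are a language $M\in\EcoRP\subseteq\MA$ and a deterministic polynomial-time algorithm with oracle $M$ that, on every circuit $C:\bits^n\to\bits^{n+1}$, outputs a string outside $\Img(C)$. In particular, $\Avoid\in\cc{FP}^{\MA}$.
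\end{theorem}

Since $\cc{P}^{\MA}\subseteq\cc{S_2P}$, this implies Li's single-valued $\cc{FS_2P}$ algorithm. It also gives $\cc{FP}^{\MA}$ constructions of all objects whose construction reduces to $\Avoid$, such as rigid matrices, Ramsey graphs and two-source extractors \cite{Kor21}.

\subsubsection{Circuit lower bounds on all large input lengths}

\begin{theorem}\label{thm:lb}
$\cc{E}^{\MA}\not\subset\ioSIZE[2^n/n]$.
\end{theorem}

Compared with \cite{RW26}, the oracle is a language, the advice bit is gone, and the bound holds almost everywhere.

\subsubsection{Removing the promise}

\begin{corollary}\label{cor:promise}
The language $M$ of Theorem~\ref{thm:main} can be chosen so that $\cc{P}^{M}=\cc{P}^{\MA}=\cc{P}^{\prMA}$. In particular, $M$ is complete for $\MA$ under polynomial-time Turing reductions.
\end{corollary}

\subsubsection{Lower bounds from derandomizing languages}

Near-maximum lower bounds for $\cc{E}^{\NP}$ were known to follow from the derandomization of a promise class, namely from $\cc{prAM}\subseteq\cc{P}^{\NP}$ \cite{AGHK11}. From the derandomization of a language, Kabanets and Impagliazzo \cite{KI04} derive that either a Boolean or an arithmetic lower bound holds; see \cite{CGGM26} for recent results of that form. We obtain a Boolean lower bound with no alternative, and an equivalence.

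\begin{corollary}\label{cor:equiv}
The following are equivalent:
\begin{enumerate}
    \item $\MA\subseteq\cc{P}^{\NP}$;
    \item $\Avoid\in\cc{FP}^{\NP}$;
    \item $\cc{E}^{\NP}\not\subset\ioSIZE[2^n/n]$.
\end{enumerate}
All three hold if $\coRP\subseteq\NP$, and hence if $\cc{P}=\cc{RP}$ or $\cc{P}=\cc{BPP}$.
\end{corollary}

The equivalence of the last two items is due to Korten \cite{Kor21}. The new implication is from the first item to the others.

\subsection{Proof Overview}

\subsubsection{Searching the GGM Tree}

Let $C:\bits^n\to\bits^{2n}$. Applying $C$ along a binary tree expands an $n$-bit string, which we call a \emph{handle}, into an exponentially long table \cite{GGM86}. Je\v{r}\'abek \cite{Jer04} and Korten \cite{Kor21} used the following observation. If a table has no handle but its two halves have handles $w_0$ and $w_1$, then $w_0\circ w_1\notin\Img(C)$. As in \cite{Li24}, we start from a table that lists too many different strings to have a handle. A walk down the tree would then solve $\Avoid$, if only we could decide which subtables have handles.

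That question has the form ``is there a $w$ such that a certain circuit $D$ vanishes on all inputs?'' We replace it by ``is there a $w$ together with a \emph{certificate} that $D$ vanishes?'' Our certificates consist of PCPs that are themselves stored under handles. Compressed PCPs also drive the argument of \cite{RW26}. What we add is that the set of valid certificates is a language in $\coRP$.

\subsubsection{Certificates That Tolerate No Errors}

The \emph{cost} of $D$ is the number of its input assignments times, roughly, the number of its multiplications. We build a PCP for the vanishing of $D$ with two properties.
\begin{enumerate}
    \item The proof is meant to be a list of codewords. Whenever it is one, the verifier either always accepts or rejects with constant probability.
    \item The proof is \emph{shorter} than the cost of $D$, by a large polynomial factor.
\end{enumerate}
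The statement ``this handle stores a list of codewords'' is again the vanishing of a circuit. By the second property, that circuit has at most half the cost of $D$, even after we pay for reading through the GGM tree. We prove the new statement in the same way, and continue until brute force applies. Going back up the chain, each proof forces the previous one to consist of exact codewords. So a single wrong symbol anywhere is noticed with constant probability.

\subsubsection{A Proof Shorter Than the Computation}

A proof this short cannot contain an encoding of the wire values of $D$. But the verifier can compute any wire value himself. We give a multiplication code in which each symbol of the encoding can be computed from few message symbols and few symbols of a short \emph{hint}.

Put the message into the Taylor coefficients of order less than $s$ of a polynomial, at all points of $\F_q^d$. This can be done with degree less than $(s+d)q$. The restriction to a line is then determined by the message along that line and by just $d$ further orders of derivatives. These further orders form the hint. We use only the directions $(1,\lambda,\dots,\lambda^{d-1})$, and take $q$ about $sd$. Each point then carries about $s^2$ message symbols and about $sd^2$ hint symbols. The proof records the hints, in a form that can be checked gate by gate.

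The code combines multiplicity codes \cite{KSY14}, lines in a small-bias set of directions \cite{BSVW03}, and the distance argument for expander codes \cite{SS96}. Encodings that are sparse up to a low-rank correction were studied by Dvir \cite{Dvi11}. Reducing degrees by alternating between rows and columns appears in \cite{Spi96}. Merlin--Arthur proofs of unsatisfiability that beat exhaustive search were given for formulas in \cite{Wil16}, and recently for circuits of unbounded depth in \cite{SNP26}. Our construction does not rely on the results of these papers.

\subsubsection{When a Certificate Is Missing}

A true statement may have no certificate, since its PCP may have no handle. The walk down the tree thus ends either with a non-image of $C$ or with a true statement that has no certificate. In the second case we try to build the missing PCP. We compute it through polynomially many smaller tables and look for a handle for each one by the same walk. The attempt must fail somewhere, and the failure gives a non-image or an uncertified true statement of at most half the cost. Cheap true statements always have certificates, so a non-image appears within polynomially many rounds.

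\section{Preliminaries}\label{sec:prelim}

Boolean circuits have fan-in two, and their size is the number of gates. Logarithms are to base two.

\begin{definition}
A language is in $\ioSIZE[t(n)]$ if, for infinitely many $n$, its restriction to $\bits^n$ has a circuit of size at most $t(n)$.
\end{definition}

\begin{definition}
A language is in $\coRP$ if some probabilistic polynomial-time algorithm accepts its members with probability $1$ and all other strings with probability at most $1/3$. A language $A$ is in $\EcoRP$ if there are $A'\in\coRP$ and a polynomial $p$ with $A=\{x:\exists y\ (|y|\le p(|x|)\text{ and }(x,y)\in A')\}$.
\end{definition}

Clearly $\NP\subseteq\EcoRP\subseteq\MA$, and $\EcoRP$ is closed under marked union. So an algorithm that uses finitely many oracles from $\EcoRP$ needs only one. As with $\NP$, such an oracle also finds witnesses, by prefix search.

A promise problem is in $\prMA$ if it has a Merlin--Arthur protocol that is correct on the inputs satisfying the promise. A $\cc{P}^{\prMA}$ algorithm must be correct with every language that agrees with its oracle on those inputs. In $\cc{E}^{\MA}$ the running time and the query length are $2^{O(n)}$.

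\begin{lemma}[\cite{Kor21}]\label{lem:stretch}
$\Avoid$ for circuits $\bits^n\to\bits^{n+1}$ reduces in $\cc{FP}^{\NP}$ to $\Avoid$ for circuits $\bits^n\to\bits^{2n}$.
\end{lemma}
\begin{proof}
Let $C_1=C$, and obtain $C_{i+1}(x)$ from $C_i(x)$ by replacing its first $n$ bits with their image under $C$. Suppose $y\notin\Img(C_{i+1})$. Either the first $n+1$ bits of $y$ are outside $\Img(C)$, or replacing them with a preimage gives a string outside $\Img(C_i)$. Start from a non-image of $C_n$ and repeat.
\end{proof}

\paragraph{Parameters.}
Until Section~\ref{sec:cor} we consider a circuit $C:\bits^n\to\bits^{2n}$ with description length $N\ge 2n$. Let $m$ be the least power of two that is at least $\max\{4N,2^{22}\}$, and put
\[ h=m^6,\qquad k=h^2,\qquad s=4h,\qquad s'=s+m,\qquad r=32h,\qquad q=64hm\;. \]
These numbers are $\poly(N)$, all but $s'$ are powers of two, and
\begin{equation}\label{eq:params}
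4s'\le r,\qquad rm=\frac q2,\qquad q\le k,\qquad \frac{12q^2rm^3}{k^2}=\frac{12\cdot 2^{17}}{m}\le\frac12,\qquad \frac{5rm^2}{k}\le\frac12\;.
\end{equation}
Let $\F$ be the field with $q$ elements, constructed by exhaustive search. We identify it $\F_2$-linearly with $\bits^{\log q}$. We assume $n\ge\log q$, since otherwise $\Img(C)$ can be listed in polynomial time.

\begin{definition}[Handles]
For $w\in\bits^n$ and a binary string $y$, define $w[y]\in\bits^n$ by $w[\epsilon]=w$ and $w[y0]\circ w[y1]=C(w[y])$. Let $\val(w,y)\in\F$ consist of the first $\log q$ bits of $w[y]$. We call $w$ a \emph{handle} for $f:\bits^\ell\to\F$ if $\val(w,y)=f(y)$ for all $y\in\bits^\ell$.
\end{definition}

We use arithmetic circuits in which linear operations are free.

\begin{definition}[Claims]
An \emph{arithmetic circuit} $D$ with $\ell$ inputs is a sequence of \emph{wires}, together with a list of outputs. The wires are the constant $1$, the $\ell$ inputs, and \emph{product gates}. A product gate multiplies two $\F$-linear combinations of earlier wires, called its \emph{factors}. An output is an $\F$-linear combination of wires. We write $S(D)$ for the number of wires, $|D|$ for the description length, and
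\[ \cost(D)=2^\ell\cdot S(D)\;. \]
We say that $D$ \emph{vanishes} if all its outputs are zero on all of $\bits^\ell$. A \emph{claim} is an arithmetic circuit of cost at most $2^m$. A claim is \emph{small} if $2^\ell<k^2q^2$, and \emph{large} otherwise.
\end{definition}

Whether a small claim vanishes can be decided in time $\poly(N,|D|)$.

\begin{fact}\label{fact:read}
For fixed $w$ and $\ell\le m$, the function $\val(w,\cdot)$ on $\bits^\ell$ has an arithmetic circuit with at most $m^2$ product gates, constructible in time $\poly(N)$.
\end{fact}
\begin{proof}
In characteristic two, a Boolean gate needs at most one product gate, and so does a selection between two bits. Each of the $\ell$ levels evaluates $C$ once and makes $n$ selections, and $N+n\le m$. A field element is a linear combination of its bits.
\end{proof}

\section{A Multiplication Code with Short Hints}\label{sec:code}

\paragraph{Notation.}
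Fix $d$ with $2\le d\le m$. Let $\Gamma=\F^d$, and let $v(\lambda)=(1,\lambda,\dots,\lambda^{d-1})$ for $\lambda\in\F$. A \emph{table} is a function $\Gamma\to\F$. A \emph{word} is a function $W:\Gamma\times\F\to\F[u]/(u^r)$. We write $W_{\lambda,i}(x)$ for the coefficient of $u^i$ in $W(x,\lambda)$, so a word consists of $qr$ tables. Tables and words are added and multiplied pointwise. A \emph{shift} replaces the argument $x$ by $x+y$, for a fixed $y\in\Gamma$.

\subsection{The Code}

\begin{definition}
For $\nu\in\{1,2\}$, the code $\Code_\nu$ consists of the words $W$ that satisfy the following conditions.
\begin{itemize}
    \item \textbf{Point condition.} For all $x\in\Gamma$ and $i<r$, the function $\lambda\mapsto W_{\lambda,i}(x)$ is a polynomial of degree at most $i(d-1)$.
    \item \textbf{Line condition.} For all $x\in\Gamma$ and $\lambda\in\F$, there is a polynomial $p$ of degree less than $\nu s'q$ such that $W(x+tv(\lambda),\lambda)\equiv p(t+u)\pmod{u^r}$ for all $t\in\F$.
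\end{itemize}
\end{definition}

Both codes are linear and closed under shifts, and $\Code_1\subseteq\Code_2$. Degrees add under multiplication in both conditions, so the product of two words of $\Code_1$ is in $\Code_2$.

\begin{lemma}[Distance]\label{lem:dist}
A nonzero word $W\in\Code_2$ is nonzero on at least a $1/16$ fraction of the positions $(x,\lambda)$.
\end{lemma}
\begin{proof}
Let $X$ be the set of $x$ for which $W(x,\cdot)$ is not identically zero, and let $\theta>0$ be its density. Fix $x\in X$. The degrees in the point condition are less than $rm=q/2$, so $W(x,\lambda)\ne0$ for at least half of all $\lambda$. For each such $\lambda$, the polynomial $p$ in the line condition is nonzero and has degree less than $2s'q\le rq/2$. It thus has fewer than $q/2$ roots of multiplicity at least $r$. Hence
\[ \Pr_{\lambda,t}[x+tv(\lambda)\in X]\ge 1/4\qquad\text{for every }x\in X\;. \]

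Expand the indicator function $f$ of $X$ in the characters $\chi_\xi(x)=(-1)^{\mathrm{Tr}\langle\xi,x\rangle}$, $\xi\in\Gamma$. For $\xi\neq0$,
\[ \mathbb{E}_{\lambda,t}[\chi_\xi(tv(\lambda))]=\Pr_\lambda[\langle\xi,v(\lambda)\rangle=0]\le (d-1)/q\le 1/8\;. \]
By Parseval's identity, $\theta/4\le\mathbb{E}_{x,\lambda,t}[f(x)f(x+tv(\lambda))]\le\theta^2+\theta/8$. So $\theta\ge1/8$, and each point of $X$ contributes at least $q/2$ nonzero positions.
\end{proof}

\subsection{Extending a Message with a Hint}

Fix a set $H\subseteq\F\setminus\{0\}$ of size $h$, and let $K=H\times H$, so that $|K|=k$. For $\kappa\in K$, let $\varphi_\kappa$ be the bivariate polynomial of individual degree less than $h$ that is $1$ at $\kappa$ and $0$ on the rest of $K$. Let $\Omega=\F\times\{s,\dots,s'-1\}$, so that $|\Omega|=qm$.

A \emph{message} is a tuple of tables $a=(a_\kappa)_{\kappa\in K}$. A \emph{hint} is a tuple of tables $b=(b_{\lambda,i})_{(\lambda,i)\in\Omega}$. Given both, put
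\[ J(x,\lambda)=\sum_{\kappa\in K}a_\kappa(x)\,\varphi_\kappa(u,u\lambda)+\sum_{i=s}^{s'-1}b_{\lambda,i}(x)\,u^i\;. \]
By the Chinese remainder theorem, there is a unique polynomial $p_{x,\lambda}$ of degree less than $s'q$ with
\begin{equation}\label{eq:hermite}
p_{x,\lambda}(t+u)\equiv J(x+tv(\lambda),\lambda)\pmod{u^{s'}}\qquad\text{for all }t\in\F\;.
\end{equation}

\begin{definition}
The \emph{extension} of $a$ by $b$ is the word $\Ext(a,b)(x,\lambda)=p_{x,\lambda}(u)\bmod u^r$.

The point condition at $x$ is a system of at most $qr$ linear equations whose coefficients do not depend on $x$. The \emph{syndrome} $\Syn(a,b)$ is the tuple of tables that lists, at each $x$, the left-hand sides of these equations for the word $\Ext(a,b)$.

For $\kappa=(\kappa_1,\kappa_2)\in K$, the \emph{decoding} of a word $W$ at $\kappa$ is the table
\[ \Dec_\kappa W=\sum_{i<s}\kappa_1^{\,i}\;W_{\kappa_2/\kappa_1,\;i}\;. \]
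\end{definition}

\begin{lemma}\label{lem:ext}
For all messages $a,a'$ and hints $b,b'$, the following hold.
\begin{enumerate}
    \item $\Ext(a,b)\in\Code_1$ if and only if $\Syn(a,b)=0$.
    \item $\Dec_\kappa\Ext(a,b)=a_\kappa$ and $\Dec_\kappa\big(\Ext(a,b)\cdot\Ext(a',b')\big)=a_\kappa a'_\kappa$.
    \item $\Ext$ and $\Syn$ are linear and commute with shifts. Their values at $x$ can be computed in time $\poly(N)$ from the values of $a$ and $b$ at the points $x+tv(\lambda)$, where $t,\lambda\in\F$.
\end{enumerate}
\end{lemma}
\begin{proof}
By uniqueness in \eqref{eq:hermite}, $p_{x+tv(\lambda),\lambda}(u)=p_{x,\lambda}(t+u)$. So $\Ext(a,b)$ always satisfies the line condition of $\Code_1$, which proves item 1.

For item 2, let $f_x=\sum_\kappa a_\kappa(x)\varphi_\kappa$, and define $f'_x$ likewise. Then $\Ext(a,b)(x,\lambda)\equiv f_x(u,u\lambda)\pmod{u^s}$. Both $f_x$ and $f_xf'_x$ have total degree at most $4h-4<s$, so reduction modulo $u^s$ leaves $f_x(u,u\lambda)$ and $(f_xf'_x)(u,u\lambda)$ unchanged. Substituting $u=\kappa_1$ and $\lambda=\kappa_2/\kappa_1$ evaluates $f_x$ and $f_xf'_x$ at $\kappa$.

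Item 3 is immediate from \eqref{eq:hermite}.
\end{proof}

\subsection{Every Message Has a Valid Hint}

We will need to compute hints through a short sequence of simple tables.

\begin{definition}
A \emph{step} forms a new table as a sum of at most $kr$ terms. Each term is a constant multiple of a shift of an earlier table, or a product of two earlier tables.
\end{definition}

\begin{lemma}\label{lem:hint}
There is a linear map $\sigma$ from messages to hints that commutes with shifts and satisfies
\[ \Enc(a):=\Ext(a,\sigma(a))\in\Code_1\qquad\text{for every message }a\;. \]
Moreover:
\begin{enumerate}
    \item In time $\poly(N)$ one can list steps that, starting from the tables of any $a$, produce all tables of $\sigma(a)$ and of $\Enc(a)$.
    \item If every $a_\kappa$ is an explicitly given function of a single coordinate of $x$, then $\sigma(a)$ can be evaluated at any point in time $\poly(N)$.
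\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde a_\kappa$ be the polynomial of individual degree less than $q$ that agrees with $a_\kappa$ on $\Gamma$. For $d$-tuples of variables $z$ and $y$, put
\[ G(z,y)=\sum_{\kappa\in K}\tilde a_\kappa(z-y)\,\varphi_\kappa(y_1,y_2)\;, \]
and let $G_{<s}$ be the part of $G$ of total degree less than $s$ in $y$. Define
\[ Q(z)=G_{<s}\big(z,\,(z_1-z_1^q,\dots,z_d-z_d^q)\big),\qquad W(x,\lambda)=Q(x+uv(\lambda))\bmod u^r\;. \]
We have $\deg Q\le d(q-1)+(s-1)q<s'q$, so $W$ satisfies the line condition of $\Code_1$. The coefficient of $u^i$ in $Q(x+uv)$ is a form of degree $i$ in $v$, so $W$ also satisfies the point condition. Thus $W\in\Code_1$.

Write $v=v(\lambda)$. At $z=x+uv$ we have $z_i-z_i^q=(u-u^q)v_i$. Since $r\le q$, it follows that
\begin{equation}\label{eq:W}
W(x,\lambda)\equiv G_{<s}(x+uv,\,uv)\pmod{u^r}\;.
\end{equation}
Modulo $u^s$, the right-hand side equals $G(x+uv,uv)=\sum_\kappa a_\kappa(x)\varphi_\kappa(u,u\lambda)$. Now set $\sigma(a)_{\lambda,i}=W_{\lambda,i}$ for $(\lambda,i)\in\Omega$. With this hint, the polynomial $u\mapsto Q(x+uv)$ satisfies \eqref{eq:hermite}. Therefore $\Ext(a,\sigma(a))=W\in\Code_1$.

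It remains to compute $W$. Write $\tilde a_\kappa(x+uv)=\sum_l T_{\kappa,\lambda,l}(x)u^l$. For a new variable $u'$,
\[ G(x+uv,\,u'v)=\sum_{\kappa,l}T_{\kappa,\lambda,l}(x)\,(u-u')^l\,\varphi_\kappa(u',u'\lambda)\;. \]
By \eqref{eq:W}, we get $W(x,\lambda)$ by keeping the terms of degree less than $s$ in $u'$, setting $u'=u$, and reducing modulo $u^r$. So each $W_{\lambda,i}$ is a linear combination of the $kr$ tables $T_{\kappa,\lambda,l}$ with $\kappa\in K$ and $l<r$. The coefficients do not depend on $a$ and are computable in time $\poly(N)$. This proves item 2, because in that case each $\tilde a_\kappa$ is a known univariate polynomial.

For item 1, fix $\kappa$ and $\lambda$. Let $\delta(z)=1-z^{q-1}$, and let $e_1,\dots,e_d$ be the unit vectors. Put
\[ T^{(0)}(x)=a_\kappa(x),\qquad T^{(i)}(x)=\sum_{t\in\F}\delta(uv_i-t)\,T^{(i-1)}(x+te_i)\quad(1\le i\le d)\;. \]
Then $T^{(d)}(x)=\sum_{y\in\Gamma}a_\kappa(x+y)\prod_i\delta(uv_i-y_i)=\tilde a_\kappa(x+uv)$. Modulo $u^r$, each coefficient of $T^{(i)}$ is a linear combination of at most $qr\le kr$ shifts of coefficients of $T^{(i-1)}$, so it takes one step. This proves item 1. These steps use no products and do not depend on $a$, so $\sigma$ is linear and commutes with shifts.
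\end{proof}

\subsection{Applying the Maps to Words}

Let $\Phi$ be a linear map on tuples of tables that commutes with shifts, such as $\sigma$ or $\Syn$. Each output of $\Phi$ is a fixed linear combination of shifts of its inputs. The same formula can be applied to a tuple of \emph{words}. This amounts to applying $\Phi$ separately for each of the $qr$ coordinates $(\lambda,i)$. We apply $\Dec_j$ to a tuple of words componentwise.

\begin{fact}\label{fact:lift}
The map $\Phi$ sends tuples of words of $\Code_2$ to tuples of words of $\Code_2$. For every tuple of words $W$ and every $j\in K$, we have $\Dec_j\Phi(W)=\Phi(\Dec_jW)$. Finally, $\Syn(W,\sigma(W))=0$ for every tuple of words $W$ indexed by $K$.
\end{fact}
\begin{proof}
The code $\Code_2$ is linear and closed under shifts. The map $\Dec_j$ is linear and commutes with shifts. The last identity holds in each coordinate by Lemmas~\ref{lem:ext} and~\ref{lem:hint}.
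\end{proof}

\section{Certificates Without a Promise}

\paragraph{Notation.}
Let $D$ be a large claim with $\ell$ inputs. Let $d$ be the largest integer with $k^2q^d\le2^\ell$, so that $2\le d\le m$. We use Section~\ref{sec:code} with this $d$. Put $B=2^\ell/(k^2q^d)$, which is a power of two less than $q$. Then
\begin{equation}\label{eq:cost}
\cost(D)=Bk^2q^d\,S(D)\;.
\end{equation}
Let $\widehat D$ consist of $B$ copies of $D$, one for each setting of the first $\log B$ inputs, with the other inputs shared. It has at most $B\cdot S(D)$ product gates, and it vanishes if and only if $D$ does. We read its input bits as a triple $(x,\kappa,j)\in\Gamma\times K\times K$.

\subsection{A Short Proof for One Claim}

We arrange the values of $\widehat D$ into messages in two ways, by rows and by columns. For a linear combination $\alpha$ of wires and $j\in K$, define messages $a^{\alpha,0,j}$ and $a^{\alpha,1,j}$ by
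\[ a^{\alpha,0,j}_\kappa(x)=\alpha(x,\kappa,j),\qquad a^{\alpha,1,j}_\kappa(x)=\alpha(x,j,\kappa)\;. \]
Thus $a^{\alpha,o,j}_\kappa=a^{\alpha,1-o,\kappa}_j$ for $o\in\bits$.

A \emph{proof} $Z$ for $D$ contains a tuple of words $Z^{g,o}=(Z^{g,o}_\omega)_{\omega\in\Omega}$ for every product gate $g$ of $\widehat D$ and every $o\in\bits$. We add unused words so that the total number is $U$, the least power of two that is at least $2qmB\,S(D)$.

A proof assigns hints to every wire $f$, namely
\[ b^{f,o,j}=\begin{cases}\Dec_jZ^{f,o}&\text{if $f$ is a product gate,}\\ \sigma(a^{f,o,j})&\text{if $f$ is an input or the constant.}\end{cases} \]
We extend $b^{\alpha,o,j}$ linearly to formal linear combinations $\alpha$ of wires, and put
\[ A^{\alpha,o,j}=\Ext(a^{\alpha,o,j},b^{\alpha,o,j})\;. \]
This word depends linearly on $\alpha$. For a product gate $g$ with factors $\alpha$ and $\beta$, define a tuple of words
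\[ W^{g,o}=\big(A^{\alpha,1-o,\kappa}\cdot A^{\beta,1-o,\kappa}\big)_{\kappa\in K}\;. \]
By Lemma~\ref{lem:ext}(2), applying $\Dec_j$ to its component $\kappa$ gives $a^{\alpha,1-o,\kappa}_j\,a^{\beta,1-o,\kappa}_j=a^{g,o,j}_\kappa$. So for every proof $Z$,
\begin{equation}\label{eq:decode}
\Dec_jW^{g,o}=a^{g,o,j}\;.
\end{equation}

\begin{definition}
The \emph{test words} of $(D,Z)$ are the following.
\begin{enumerate}
    \item For each product gate $g$ of $\widehat D$ and each $o\in\bits$, the components of $\Syn(W^{g,o},Z^{g,o})$.
    \item For each output $\alpha$ of $\widehat D$ and each $j\in K$, the word $A^{\alpha,0,j}$.
\end{enumerate}
We say that $Z$ \emph{passes} if all test words are identically zero.
\end{definition}

\begin{lemma}\label{lem:pcp}
Let $Z$ be a proof for a large claim $D$.
\begin{enumerate}
    \item With oracle access to $Z$, all test words can be evaluated at a given position in time $\poly(N,|D|)$.
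    \item If $Z$ passes, then $D$ vanishes.
    \item If all words of $Z$ are in $\Code_2$ and $Z$ does not pass, then some test word is nonzero on at least a $1/16$ fraction of the positions.
\end{enumerate}
\end{lemma}
\begin{proof}
A value of a message $a^{\alpha,o,j}$ is found by evaluating $\widehat D$ on one input. A value of a hint is found by reading $Z$ or, for inputs and the constant, by Lemma~\ref{lem:hint}(2). One application of Lemma~\ref{lem:ext}(3) then evaluates the words $A^{\alpha,o,j}$, and hence $W^{g,o}$. A second application evaluates the syndromes. In particular, there is no recursion along the depth of $D$. The number of test words is $\poly(N,|D|)$, so item 1 follows.

If $A^{\alpha,0,j}=0$ for all $j$, then $\alpha(x,\kappa,j)=\Dec_\kappa A^{\alpha,0,j}(x)=0$ on all inputs. This proves item 2.

For item 3, call a wire $f$ \emph{sound} if $A^{f,o,j}\in\Code_1$ for all $o$ and $j$. The inputs and the constant are sound by Lemma~\ref{lem:hint}. Suppose that all wires before a product gate $g$ are sound. Then the components of $W^{g,o}$ are in $\Code_2$, and by Fact~\ref{fact:lift} so are the test words of $g$. If one of them is nonzero, Lemma~\ref{lem:dist} finishes the proof. Otherwise Fact~\ref{fact:lift} and \eqref{eq:decode} give
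\[ \Syn(a^{g,o,j},b^{g,o,j})=\Dec_j\Syn(W^{g,o},Z^{g,o})=0\;, \]
so $g$ is sound by Lemma~\ref{lem:ext}(1). By induction we may assume that all wires are sound and all test words of gates are zero. Then the test words of the outputs are in $\Code_1$. One of them is nonzero, and Lemma~\ref{lem:dist} applies to it.
\end{proof}

The \emph{initial tables} of $D$ are the tables $x\mapsto\alpha(x,\kappa,j)$, where $\alpha$ is a factor of a product gate of $\widehat D$ and $\kappa,j\in K$. Each has an arithmetic circuit with at most $S(D)$ wires, obtained from $D$ by fixing some inputs and choosing a new output.

\begin{lemma}\label{lem:honest}
Every large claim $D$ that vanishes has a passing proof $Z^*$ whose words are all in $\Code_2$. In time $\poly(N,|D|)$ one can list steps that produce all tables of $Z^*$ from the initial tables of $D$.
\end{lemma}
\begin{proof}
Go through the product gates in order and set $Z^{g,o}=\sigma(W^{g,o})$. This is well defined because $W^{g,o}$ involves only earlier wires. Let the unused words be zero, and call the result $Z^*$.

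By Fact~\ref{fact:lift} and \eqref{eq:decode}, $b^{g,o,j}=\sigma(a^{g,o,j})$. By linearity, $A^{\alpha,o,j}=\Enc(a^{\alpha,o,j})\in\Code_1$ for every $\alpha$. So the components of $W^{g,o}$, and then those of $Z^{g,o}$, are in $\Code_2$. The test words of gates are zero by the last part of Fact~\ref{fact:lift}. The test words of outputs are $\Enc(0)=0$, since $D$ vanishes.

To compute $Z^*$, first apply Lemma~\ref{lem:hint}(1) to obtain $\Enc(a^{\alpha,o,j})$ for every factor $\alpha$. A table of a product of two words is a sum of at most $r$ products of tables, so each table of $W^{g,o}$ takes one more step. Then apply Lemma~\ref{lem:hint}(1) in each of the $qr$ coordinates to obtain $\sigma(W^{g,o})$. The zero table is a step with no terms.
\end{proof}

\subsection{Checking a Proof Is a Cheaper Claim}

Number the words of a proof for $D$ by strings $c\in\bits^{\log U}$. A proof is then an $\F$-valued function of a binary address $(c,\lambda,i,x)$, written in this order. Since $U\le4qmB\,S(D)$, it follows from \eqref{eq:params} and \eqref{eq:cost} that
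\begin{equation}\label{eq:shrink}
Uq^d\cdot3qrm^2\;\le\;\frac{12q^2rm^3}{k^2}\cdot\cost(D)\;\le\;\frac{\cost(D)}2\;.
\end{equation}
In particular, addresses have at most $m$ bits. For $w\in\bits^n$, let $Z[w]$ be the proof for $D$ that has $w$ as a handle.

\begin{lemma}\label{lem:check}
Given $C$, a large claim $D$ and $w\in\bits^n$, one can construct in polynomial time a claim $\Chk(D,w)$ that vanishes if and only if all words of $Z[w]$ are in $\Code_2$. It has at most $3qrm^2$ wires, at most $2qr$ outputs, and cost at most $\cost(D)/2$.
\end{lemma}
\begin{proof}
The input is a pair $(c,x)\in\bits^{\log U}\times\Gamma$. For word number $c$, the circuit tests the point condition at $x$, and the line condition with base point $(0,x_2,\dots,x_d)$ and $\lambda=x_1$. This covers all line conditions. Indeed, a line condition does not depend on which point of the line is the base point, and every line in direction $v(\lambda)$ has a point with first coordinate $0$.

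Each of the two conditions says that $qr$ symbols of $Z[w]$ form a vector in a fixed subspace of $\F^{qr}$. The circuit reads these $2qr$ symbols using Fact~\ref{fact:read}, and outputs the parity checks of the two subspaces. The parity checks need no product gates. The bits of $v(x_1)$ need at most $d\log^2q\le m^2$ product gates, and every address bit is an $\F_2$-affine function of these bits and the inputs. So there are at most $1+m+m^2+2qrm^2\le3qrm^2$ wires. The bound on the cost is \eqref{eq:shrink}.
\end{proof}

\subsection{The Certificates}

\begin{definition}
Certificates, relative to $C$, are sequences of $n$-bit strings defined by recursion on the cost.
\begin{itemize}
    \item A small claim has the empty sequence as its only certificate if it vanishes. Otherwise it has no certificate.
    \item A certificate for a large claim $D$ is a sequence $(w,\pi)$ such that the proof $Z[w]$ for $D$ passes and $\pi$ is a certificate for $\Chk(D,w)$.
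\end{itemize}
\end{definition}

The cost at least halves at each level, so a certificate contains at most $m$ strings. By Lemma~\ref{lem:pcp}(2), a claim that has a certificate vanishes.

\begin{theorem}\label{thm:corp}
The language $\{(C,D,\pi):D\text{ is a claim and }\pi\text{ is a certificate for }D\text{ relative to }C\}$ is in $\coRP$.
\end{theorem}
\begin{proof}
Reject malformed inputs. Let $\pi=(w_0,\dots,w_{t-1})$, where $t\le m$. Compute $D_0=D$ and $D_{i+1}=\Chk(D_i,w_i)$ for $i<t$, rejecting if one of $D_0,\dots,D_{t-1}$ is small. Reject unless $D_t$ is small and vanishes. Finally, for each $i<t$, evaluate all test words of $(D_i,Z[w_i])$ at $20$ independent random positions, and accept if all values are zero. By Lemmas~\ref{lem:pcp}(1) and~\ref{lem:check}, this takes polynomial time. A certificate is always accepted.

Suppose that $\pi$ survives the deterministic checks but is not a certificate. Take the largest $i$ for which the proof $Z[w_i]$ for $D_i$ does not pass. Then $(w_{i+1},\dots,w_{t-1})$ is a certificate for $D_{i+1}$, so $D_{i+1}$ vanishes. By Lemma~\ref{lem:check}, all words of $Z[w_i]$ are in $\Code_2$. By Lemma~\ref{lem:pcp}(3), the algorithm accepts with probability at most $(15/16)^{20}<1/3$.
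\end{proof}

\section{Circuit Lower Bound for \texorpdfstring{$\cc{E}^{\MA}$}{E with an MA Oracle}}

Call a claim \emph{uncertified} if it vanishes but has no certificate. Every uncertified claim is large. The algorithms in the next two lemmas are deterministic, receive $C$ as an additional input, and use a fixed oracle in $\EcoRP$.

\subsection{Looking for a Handle}

\begin{lemma}\label{lem:store}
There is a polynomial-time oracle algorithm with the following behavior. Its input is an arithmetic circuit $E$ with $\ell$ inputs and one output, such that $2^\ell(S(E)+m^2)\le2^m$. It returns one of:
\begin{enumerate}
    \item a handle for the function computed by $E$ on $\bits^\ell$;
    \item a $2n$-bit string outside $\Img(C)$;
    \item an uncertified claim with at most $\ell$ inputs, at most $S(E)+m^2$ wires, and one output.
\end{enumerate}
\end{lemma}
\begin{proof}
For a string $p$ of length at most $\ell$ and $w\in\bits^n$, let $\Eq(p,w)$ be the claim that computes
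\[ y\mapsto E(p\circ y)-\val(w,y)\qquad\text{on }\bits^{\ell-|p|}\;. \]
By Fact~\ref{fact:read}, it has at most $S(E)+m^2$ wires. Call $p$ \emph{good} if $\Eq(p,w)$ has a certificate for some $w$. By Theorem~\ref{thm:corp}, an oracle in $\EcoRP$ decides whether $p$ is good, and finds such a $w$ if it is.

If the empty string is good, the corresponding $w$ is a handle for $E$, and we return it. Otherwise, note that every $p$ of length $\ell$ is good: for any $w$ that begins with the bits of $E(p)$, the claim $\Eq(p,w)$ is small and vanishes. Start at the empty string, and keep moving to a child that is not good for as long as one exists. We stop at a string $p$ that is not good, although $p0$ and $p1$ are.

Find $w_0$ and $w_1$ such that $\Eq(p0,w_0)$ and $\Eq(p1,w_1)$ have certificates. Both claims vanish. Ask the oracle whether $w_0\circ w_1\in\Img(C)$, and return this string if it is not. If it is, find $w$ with $C(w)=w_0\circ w_1$. Then $\Eq(p,w)$ vanishes. It has no certificate because $p$ is not good, so we return it.
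\end{proof}

\subsection{The \texorpdfstring{$\cc{FP}^{\MA}$}{FP(MA)} Algorithm}

\begin{lemma}[Descent]\label{lem:descent}
There is an oracle algorithm that, given an uncertified claim $D$, runs in time $\poly(N,|D|)$ and returns either a $2n$-bit string outside $\Img(C)$ or an uncertified claim $D'$. In the second case $D'$ has at most $2qr$ outputs, and
\[ \cost(D')\le\cost(D)/2,\qquad S(D')\le S(D)+4krm^2\;. \]
\end{lemma}
\begin{proof}
The claim $D$ is large and vanishes, so Lemma~\ref{lem:honest} provides a proof $Z^*$ and a list of steps. We try to find a handle for $Z^*$.

\emph{Storing the tables.} Process the initial tables, and then the tables produced by the steps, in order. For each one, we form an arithmetic circuit $E$ on the bits of $x\in\Gamma$ that computes it. For an initial table, $S(E)\le S(D)$. For a step, $E$ reads the earlier tables through the handles already found. A shift only complements some address bits. Each term thus needs at most two reads and one further product, so
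\[ S(E)\le1+m+kr(2m^2+1)\le3krm^2\;. \]
In both cases $S(E)+m^2\le S(D)+4krm^2\le5krm^2S(D)$. By \eqref{eq:params} and \eqref{eq:cost},
\[ q^d\big(S(E)+m^2\big)\le\frac{5rm^2}{k}\cdot\cost(D)\le\frac{\cost(D)}{2}\;. \]
So Lemma~\ref{lem:store} applies to $E$. If it returns a non-image or an uncertified claim, we return the same, and the required bounds hold. Otherwise we record the handle and go on.

\emph{Merging the handles.} We now have a handle for each of the $Uqr$ tables of $Z^*$. This number is a power of two and is $\poly(N,|D|)$. Place the handles at the leaves of a perfect binary tree, indexed by $(c,\lambda,i)$. Working upwards, use the oracle to label each inner vertex with a preimage under $C$ of the concatenated labels of its children. If some preimage does not exist, we have found a non-image and return it. Otherwise the root receives a label $w$ with $Z[w]=Z^*$.

In that case we return $D'=\Chk(D,w)$. It vanishes because all words of $Z^*$ are in $\Code_2$. If it had a certificate $\pi$, then $(w,\pi)$ would be a certificate for $D$, because $Z^*$ passes. So $D'$ is uncertified. The bounds follow from Lemma~\ref{lem:check} and $q\le k$.
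\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:stretch}, we may assume that $C:\bits^n\to\bits^{2n}$ is as in Section~\ref{sec:prelim}. Let $E_0$ take a string $y\in\bits^{n+1}$ followed by an index $i$ of $\lceil\log(n+1)\rceil$ bits. It outputs the $i$th bit of $y$, or $0$ if $i$ is out of range. It has at most $2n+1$ inputs and can be built with at most $m^2$ wires. Since $2n\le m/4$, Lemma~\ref{lem:store} applies to it.

The function computed by $E_0$ has no handle. If $w$ were one, then $w[y]$ would determine $y$, so $y\mapsto w[y]$ would be an injection from $\bits^{n+1}$ into $\bits^n$. Hence Lemma~\ref{lem:store} returns a non-image of $C$, or an uncertified claim with at most $2m^2$ wires.

Apply Lemma~\ref{lem:descent} repeatedly until a non-image appears. The cost is a positive integer that starts at no more than $2^m$ and at least halves in each round. So at most $m$ rounds return a claim. All these claims have at most $2m^2+4krm^3$ wires and at most $2qr$ outputs, so each round takes time $\poly(N)$.

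Let $M$ be the marked union of $\cc{SAT}$ and the finitely many $\EcoRP$ languages queried above.
\end{proof}

\subsection{Circuit Lower Bound and Corollaries}\label{sec:cor}

We use two known results.

\begin{lemma}[\cite{FM05}; see also {\cite[Section 2.3]{CHR24}}]\label{lem:tt}
There is a constant $c$ such that, for $n\le t\le2^n$, one can construct in time $2^{O(n)}$ a circuit $\cc{TT}_{n,t}$ with at most $(t+1)(c+\log(n+t))$ inputs and $2^n$ outputs, whose image contains the truth table of every $n$-input circuit of size at most $t$.
\end{lemma}

\begin{theorem}[\cite{IW97}]\label{thm:iw}
There are a constant $c$ and a polynomial-time algorithm with the following property. Given $1^t$ and the truth table of a function on $\ell=\lceil c\log t\rceil$ bits that has no circuit of size $2^{\ell/2}$, it outputs a list of $t$-bit strings. For every $t$-input circuit of size at most $t$, the fraction of the list that it accepts is within $1/10$ of its acceptance probability.
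\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $t=\lfloor2^n/n\rfloor$. The circuit $\cc{TT}_{n,t}$ has at most $(t+1)(n-\log n+O(1))$ inputs, which is less than $2^n$ for large $n$. Add unused inputs until there are $2^n-1$. Define a language by letting its truth table at each large length $n$ be the output of Theorem~\ref{thm:main} on this circuit. The language is in $\cc{E}^M$, and it has no circuit of size at most $2^n/n$ at any large length.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:promise}]
Clearly $\cc{P}^M\subseteq\cc{P}^{\MA}\subseteq\cc{P}^{\prMA}$. For the converse, it suffices to show that every problem in $\prMA$ agrees, on its promise, with some language in $\cc{P}^M$.

Take a protocol with error at most $1/3$. Let $t$ be a sufficiently large polynomial bound on the number of Arthur's coins and on the size of his circuit once the input and Merlin's message are fixed. By the previous proof, we can compute the truth table needed in Theorem~\ref{thm:iw} in time $\poly(t)$ with oracle $M$. Generate the list. Then ask whether some message of Merlin makes Arthur accept on at least half of the list. This is an $\NP$ question, so $M$ can answer it, and the answer is correct whenever the promise holds.
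\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
If $M\in\cc{P}^{\NP}$, then $\Avoid\in\cc{FP}^{\NP}$ by Theorem~\ref{thm:main}. So item 1 implies item 2. The proof of Theorem~\ref{thm:lb} shows that item 2 implies item 3. Under item 3, the truth table needed in Theorem~\ref{thm:iw} can be computed in time $\poly(t)$ with an $\NP$ oracle, and the proof of Corollary~\ref{cor:promise} gives item 1. Finally, if $\coRP\subseteq\NP$, then $M\in\NP$, and item 2 follows.
\end{proof}

\begin{remark}
Our proof uses the individual gates of $C$, so unlike \cite{Li24} we claim no relativized version. We do not obtain a near-maximum lower bound for $\cc{E}^{\NP}$ or for Merlin--Arthur time $2^{O(n)}$ itself. For the first class, Corollary~\ref{cor:equiv} shows that an almost-everywhere bound is equivalent to $\MA\subseteq\cc{P}^{\NP}$. For the second, an almost-everywhere bound faces the algebrization barrier of \cite{CHR26}.
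\end{remark}

\end{document}
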